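\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}

\title{A Coulomb Phase of the Six Vertex Model on the Diamond Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The 6-vertex (ice) model on the diamond lattice is proved to have a Coulomb phase for an open set of translation invariant weights. For these weights the correlation of two monopoles is bounded below uniformly in their distance and in the volume, and the structure factor has a pinch point. One of the three weights is assumed to be small, so the isotropic point is not covered. Reflection positivity is not used.
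\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

The ice rule was first formulated in three dimensions. Orientations of the diamond lattice with two arrows entering each vertex describe the protons in cubic ice \cite{Pa} and in the ferroelectric KDP \cite{Sl}, and the magnetic moments in pyrochlore spin ice \cite{CMS}. The planar version was solved by Lieb \cite{Li}. On the diamond lattice no solution is available. Nagle \cite{Na} proved that Slater's model freezes below a first order transition, but the disordered regime has been studied mainly by series expansions, field theory and simulation.

Physicists expect the disordered regime to be a \emph{Coulomb phase} \cite{HKMS,IGMS,He}, both for equal weights and for the anisotropic weights produced by strain \cite{JCHM}. Such a phase has two standard signatures. Violations of the ice rule, called monopoles, are \emph{deconfined}: separating a pair costs a bounded free energy. The structure factor has a \emph{pinch point}: near the origin it vanishes in the longitudinal direction and stays positive in the transverse ones. To our knowledge, neither property has been proved for the 6-vertex model on the diamond lattice at any weights in the interior of the disordered regime.

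The closest rigorous results concern dimers on $\ZZ^d$, $d\geq3$. Taggi \cite{Ta} proved that monomer correlations are uniformly positive, and Quitmann and Taggi \cite{QT} obtained macroscopic loops for double dimers. These results rest on reflection positivity, which is not known for the model considered here. For unbounded integer currents, dual to the Villain and XY models, there are other methods \cite{FS,GS}. They use a positive dual spin measure, whereas the dual weights of the ice model change sign.

In this paper we prove both signatures. Denote the weights of the three pairs of vertices by $a,b,c$. Our main result, Theorem \ref{thm:main}, applies when $|a-b|\leq\theta c$ with a fixed $\theta<1$ and $c/(a+b)$ is small enough. For $a=b$ this is the low temperature regime of Slater's model, or of the strained spin ice of \cite{JCHM}, with the sign of the energy splitting reversed.

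The proof has two parts. First we show that, after conditioning, the model contains an exact multinomial dimer model in the sense of Kenyon and Pohoata \cite{KP}, and we prove a Peierls bound for the edges of this model that carry few dimers. Then we add one unit of flux along a random path avoiding those edges and estimate a second moment. The paths are a variant of the unpredictable paths of Benjamini, Pemantle and Peres \cite{BPP} and of H\"aggstr\"om and Mossel \cite{HM}. Second moment arguments with such paths were used by Peres and Sly \cite{PS} for perturbed lattices, and in \cite{AMMSS,GS} for group synchronization and continuous symmetry breaking.

Several questions remain open. We do not reach Pauling's point $a=b=c$, and our threshold for $c/(a+b)$ is not uniform as $\theta\to1$. We also do not obtain the predicted dipolar asymptotics of the correlations.

The paper is arranged as follows. Section 1 defines the model and states the theorem. Section 2 constructs the dimer model, and Section 3 proves the Peierls bound. Section 4 contains the second moment estimate, from which the theorem is deduced in Section 5. Two lemmas about paths are proved in the appendices.

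\section{The 6-vertex model on the diamond lattice}

\subsection{The Lattice and the Weights}
For $L$ divisible by $4$, the periodic diamond lattice has vertices
\[
V_L=\{(x,y,z)\in(\ZZ/L\ZZ)^3:\ x\equiv\lfloor z/2\rfloor,\ \ y\equiv\lceil z/2\rceil \pmod 2\}.
\]
We call $z$ the \emph{level} of the vertex. \emph{Bonds} join $(x,y,z)$ to $(x\pm1,y,z-1)$ if $z$ is even, and to $(x,y\pm1,z-1)$ if $z$ is odd. The bonds between levels $z-1$ and $z$ form \emph{layer} $z$. A layer is a disjoint union of closed zigzag \emph{lines}, which are $x$-lines for even $z$ and $y$-lines for odd $z$. Every line of layer $z$ meets every line of layer $z+1$ in exactly one vertex.

The arrow on a bond is recorded as $\sigma=\pm1$, according to its direction along the $x$ or $y$ axis. At a vertex, write $\sigma_W,\sigma_E$ for the arrows on the $x$-line and $\sigma_S,\sigma_N$ for those on the $y$-line. The six states allowed by the ice rule have weights
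\[
a:\ \sigma_W=\sigma_E=\sigma_S=\sigma_N,\qquad
b:\ \sigma_W=\sigma_E=-\sigma_S=-\sigma_N,\qquad
c:\ \sigma_W=-\sigma_E=-\sigma_S=\sigma_N .
\]
A vertex of type $c$ is a \emph{sink} if $\sigma_W=1$ and a \emph{source} otherwise. We normalize $a+b+c=2$. The partition function is denoted by $Z$ and the Gibbs measure by $\PP$.

\subsection{Monopoles and the Structure Factor}
For vertices $u\neq v$, consider the orientations with three arrows leaving $u$, three arrows entering $v$, and the ice rule elsewhere. Give $u$ and $v$ weight $1$. The \emph{monopole correlation} $G_L(u,v)$ is the total weight of these orientations divided by $Z$.

The \emph{vertical flux} $j(v)\in\{0,\pm1\}$ is the number of upward arrows on the two lower bonds at $v$, minus one. Its \emph{structure factor} is
\[
S_L(\xi)=\frac1{|V_L|}\,\EE\Big|\sum_{v\in V_L}j(v)e^{i\xi\cdot v}\Big|^2,\qquad \xi\in\tfrac{2\pi}{L}\ZZ^3\cap(-\pi,\pi]^3 .
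\]
By the ice rule the sum of $j$ over a level does not depend on the level. Therefore
\begin{equation}\label{eq:long}
S_L(0,0,\xi_3)=0\qquad\text{for }\xi_3\neq0 .
\end{equation}

\begin{theorem}\label{thm:main}
For every $\theta\in[0,1)$ there is $\eps_0>0$ with the following property. If $0<c\leq\eps_0$ and $|a-b|\leq\theta c$, then there is $\kappa>0$ such that for all sufficiently large $L$:
\begin{enumerate}
\item[(i)] $G_L(u,v)\geq\kappa$ for all $u\neq v$;
\item[(ii)] $S_L(\xi)\geq\kappa$ whenever $0<|\xi|\leq\kappa$ and $\xi_3^2\leq\xi_1^2+\xi_2^2$.
\end{enumerate}
\end{theorem}

Part (i) is deconfinement, and part (ii) together with (\ref{eq:long}) is the pinch point.

From now on we write $\eps=c$. The reflection $x\mapsto-x$ exchanges $a$ and $b$, so we assume $a\geq b$. The letter $C$ denotes absolute constants. The size $L$ is always large in terms of all the other parameters.

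\subsection{The Loop Representation}
We use the standard expansion of the vertex weight into pairings of the four bonds, see for example \cite{Ue,CLL}. Let $P_0,P_+,P_-$ be the indicators that the arrows run consistently along the pairings $WE|SN$, $WN|SE$, $WS|EN$. Put
\[
W_0=P_0,\quad W_1=\tfrac12(P_++P_-),\quad W_2=P_+,\qquad
\pi_0=1-\eps,\quad \pi_1=\eps-(a-b),\quad \pi_2=a-b .
\]
The $\pi_i$ are probabilities, $\pi_1\geq(1-\theta)\eps$, and the vertex weight equals $\sum_i\pi_iW_i$. We extend $\PP$ to pairs $(\tau,\sigma)$, with $\tau_v\in\{0,1,2\}$, using the weight $\prod_v\pi_{\tau_v}W_{\tau_v}(\sigma)$. A vertex with $\tau_v\neq0$ is a \emph{mirror} of \emph{kind} $\tau_v$. Sinks and sources are always mirrors.

If $W_1$ is also expanded, every vertex receives a pairing. The bonds then form loops, each with two possible orientations. We write $g\lra g'$ if the bonds $g,g'$ are on the same loop.

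Let $X$ be a set of at most two bonds. The \emph{cut model} is obtained by splitting each bond of $X$ into two halves with separate arrows. Its partition function and measure are $Z^X$ and $\PP^X$. For $X=\{g,g'\}$, let $Z(g,g')$ be the weight of the configurations in which the halves of $g$ point away from its midpoint and the halves of $g'$ point towards its midpoint.

\begin{lemma}\label{lem:loops}
\begin{enumerate}
\item[(a)] $Z^X\leq4Z$, and $\pi_i/2\leq\PP^X(\tau_v=i\mid\tau_u,\ u\neq v)\leq2\pi_i$.
\item[(b)] If $g\neq g'$ are bonds at $u$ and $v$ respectively, then $G_L(u,v)\geq Z(g,g')/Z=\frac12\PP(g\lra g')$.
\item[(c)] If $g_1,g_2$ share a vertex, then $\PP(g_1\lra g')\leq(C/\pi_1)\,\PP(g_2\lra g')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Summing over the arrows gives a factor $2$ for each curve, closed or open. Cutting a bond, or changing one pairing, alters the number of curves by at most one. This proves (a).

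Given the pairings, there is one way to orient the curves through $g,g'$ as required in $Z(g,g')$ if $g\lra g'$, and none otherwise. This gives the equality in (b). For the inequality, reverse the half of $g$ at $u$ and the half of $g'$ at $v$, and use $a,b,c\leq1$.

Finally, suppose that $g_1\lra g'$ and that $g_2$ is on another loop. Changing the pairing at the common vertex merges the two loops. Each pairing has weight at least $\pi_1/2$, and (c) follows.
\end{proof}

\section{The Coarse Dimer Model}

\subsection{Patches and Stretches}
Let $\zeta\in(0,\frac1{10})$ be a constant depending only on $\theta$, to be fixed in (\ref{eq:zeta}). Let $p$ be an even integer nearest to $\eps^{-4/5}$, and let $n$ be a multiple of $p$ nearest to $\zeta/\eps$. Thus $\eps n\to\zeta$ as $\eps\to0$. The following objects are defined on the infinite lattice.

The \emph{patch} $(i,j,z)$ is the set of vertices of level $z$ with $in\leq x<(i+1)n$ and $jn\leq y<(j+1)n$. The distance between two patches is the $\ell^\infty$ distance between their indices.

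Divide each line of layer $z$ into \emph{stretches} of $2n$ vertices, on which the running coordinate lies in $[in,(i+2)n)$ with $i\equiv\lfloor z/2\rfloor\pmod2$. A \emph{node} is a family of $n/2$ stretches with the same $z$ and $i$ and with transverse coordinate in one interval $[jn,(j+1)n)$.

A node covers four patches, and each patch is the set of all crossings of one $x$-node with one $y$-node. So the nodes are the vertices, and the patches are the edges, of a 4-regular bipartite graph $\HH$. This graph is invariant under the index shifts $2\ZZ\times2\ZZ\times4\ZZ$, which we identify with $\ZZ^3$. It is connected: the patches $(i,j,z-1)$ and $(i,j,z)$ always share a node, and $(i,j,z)$ shares a node with $(i+1,j,z)$, or with $(i,j+1,z)$, for suitable $z$. Fix an $x$-node, and denote its translate by $u\in\ZZ^3$ by $\alpha(u)$.

Let $\Lambda$ be the set of patches contained in the cube $[-L/3,L/3]^3$. We regard a neighborhood of this cube as part of the torus.

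\subsection{Dimers}
A \emph{dimer} is a sink that lies in a patch of $\Lambda$ and is the only mirror on each of its two stretches. These two stretches are called \emph{active}. Let $k_e$ be the number of dimers in the patch $e$, and let $N_\alpha$ be the number of active stretches in the node $\alpha$. Then
\begin{equation}\label{eq:deg}
\sum_{e\ni\alpha}k_e=N_\alpha\qquad\text{for every node }\alpha .
\end{equation}
The \emph{frame} $F$ of a configuration consists of the set of active stretches, the values of $\tau$ off these stretches, and the arrows on all bonds that are not interior to an active stretch.

\begin{proposition}\label{prop:dimer}
Given $F$, the dimers form a uniformly random perfect matching of the active $x$-stretches with the active $y$-stretches, in which matched stretches cross in $\Lambda$. The law of $(F,k)$ has the form
\begin{equation}\label{eq:mu}
\mu(F,k)=w(F)\prod_{e\in\Lambda}\frac1{k_e!}
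\end{equation}
on the set $\Omega_0$ of pairs satisfying (\ref{eq:deg}).
\end{proposition}
\begin{proof}
The arrows at the two ends of an active $x$-stretch point inwards, and those of an active $y$-stretch point outwards. Given a matching, put mirrors at the matched crossings and set $\tau=0$ on the rest of the active stretches. There is a unique compatible choice of the interior arrows, and it makes the matched crossings sinks. The mirrors on inactive stretches do not depend on the matching, so the new configuration has frame $F$.

After summing over its kind, each dimer has weight $\eps$. Hence all matchings have the same weight. The number of matchings with given $k$ is
\[
\prod_\alpha\frac{N_\alpha!}{\prod_{e\ni\alpha}k_e!}\ \prod_ek_e!=\prod_\alpha N_\alpha!\ \prod_e\frac1{k_e!}.\qedhere
\]
\end{proof}

\subsection{Monopoles in the Dimer Model}
We use (\ref{eq:mu}) to define $\mu(F,k)$ for every $k\in\ZZ_{\geq0}^\Lambda$. Fix $\alpha=\alpha(u)$ and $\beta=\alpha(u')$ with $|u-u'|_\infty\geq3$ and with all their patches in $\Lambda$. Let $\mathcal A$ be the set of frames in which each of $\alpha,\beta$ contains a stretch with no mirrors. By Lemma \ref{lem:loops}(a), a stretch has no mirrors with conditional probability at least $1-4\eps n\geq\frac12$. Hence
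\begin{equation}\label{eq:A}
\PP(F\notin\mathcal A)\leq2^{1-n/2}.
\end{equation}
Let $\Omega_\pm$ be the set of pairs $(F,k)$ with $F\in\mathcal A$ that satisfy (\ref{eq:deg}) with $N_\alpha,N_\beta$ replaced by $N_\alpha\pm1$, $N_\beta\mp1$.

\begin{lemma}\label{lem:embed}
Let $g$ and $g'$ range over the bonds leaving the ends of the stretches of $\alpha$ and of $\beta$, respectively. For every set $\mathcal S$ of vectors $k$,
\[
\mu(\Omega_+)\leq n^3\max_{g,g'}\PP(g\lra g'),\qquad
\mu(\Omega_-\cap\{k\in\mathcal S\})\leq4n^3\max_{g,g'}\PP^{\{g,g'\}}(k\in\mathcal S).
\]
\end{lemma}
\begin{proof}
Let $(F,k)\in\Omega_+$, so that $N_\beta\geq1$. Take the first stretch $s$ of $\alpha$ with no mirrors. Exactly one of its end bonds, $g$, points outwards. Cut $g$, reverse the half adjacent to $s$, and declare $s$ active. Take also the first active stretch $s'$ of $\beta$ and cut its eastern end bond $g'$. Direct all of $s'$ and the adjacent half of $g'$ eastwards, and declare $s'$ inactive, with no mirrors.

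Every matching of the new active stretches with counts $k$ gives a configuration counted in $Z(g,g')$, with dimer counts $k$. Its weight is the same as that of a matching of the original frame. By the count in Proposition \ref{prop:dimer}, these configurations have total weight
\[
Z\mu(F,k)\,\frac{N_\alpha+1}{N_\beta}\geq\frac{Z\mu(F,k)}n .
\]
The pair $(F,k)$ can be recovered from $g,g'$ and any one of them. There are $n^2$ pairs $(g,g')$, so Lemma \ref{lem:loops}(b) gives the first bound. The same construction with $\alpha$ and $\beta$ exchanged, together with $Z^X\leq4Z$, gives the second.
\end{proof}

\section{Patches with Few Dimers}

This section is devoted to the following Peierls bound.

\begin{proposition}\label{prop:peierls}
Let $\theta<1$, $M\geq1$ and $q>0$. If $\eps$ is small enough, then for every $X$ with $|X|\leq2$ and every $A\subset\Lambda$,
\[
\PP^X(k_e\leq M\text{ for all }e\in A)\leq q^{|A|}.
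\]
\end{proposition}

Lemma \ref{lem:loops}(a) controls the positions of the mirrors, but it does not show that any of them are sinks. For this we resample the mirrors inside small cells and bound the resulting sum by traces of $2\times2$ matrices. The following inequality is what penalizes a shortage of sinks. Here $\|\cdot\|$ is the Frobenius norm, and for a probability vector $\rho=(\rho_+,\rho_-,\rho_0)$ we put
\[
R(\rho)=\begin{pmatrix}\sqrt{\rho_0/2}&\sqrt{\rho_+}\\ \sqrt{\rho_-}&\sqrt{\rho_0/2}\end{pmatrix}.
\]

\begin{lemma}\label{lem:matrix}
There is an absolute constant $\chi\in(0,1)$ such that $\|R(\rho)R(\rho')\|\leq0.9$ whenever $\rho_+,\rho'_+\leq\chi$.
\end{lemma}
\begin{proof}
Suppose first that $\rho_+=\rho'_+=0$. Write $\rho_0=\cos^2\phi$ and $\rho_0'=\cos^2\phi'$ with $\phi,\phi'\in[0,\pi/2]$, and let $t=\cos(\phi+\phi')$. Then
\[
\|R(\rho)R(\rho')\|^2=\tfrac12\cos^2\phi\cos^2\phi'+\tfrac12\sin^2(\phi+\phi')\leq\tfrac18(1+t)^2+\tfrac12(1-t^2)\leq\tfrac23 .
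\]
The lemma follows by uniform continuity.
\end{proof}

We now fix
\begin{equation}\label{eq:zeta}
\omega=(1-\theta)^2/100,\qquad \zeta=\chi\omega/200,\qquad \delta=\omega\zeta^2/1000 .
\end{equation}

\subsection{Regular Patches}
Divide each line into \emph{windows}, on which the running coordinate lies in an interval $[ip,(i+1)p)$. Divide each level in the same way into $p\times p$ \emph{cells}. A mirror is \emph{lonely} if it is the only mirror in each of its two windows.

Let $K\geq1$. For a patch $e$ of level $z$, consider the square of $(2K+1)^2$ patches centered at $e$. Let $Q_e$ be the set of vertices over this square with levels in $[z-1,z+1]$, and let $Q_e^+$ be the same with levels in $[z-2,z+2]$. The \emph{middle lines} are the lines of layers $z$ and $z+1$, restricted to $Q_e$.

Let $h\neq h'$ be cells of $e$ in the same row, that is, with the same range of $y$. An $x$-line \emph{links} them if it has exactly two mirrors in the $x$-range of $e$, both of kind 1, one in $h$ and one in $h'$. We call $e$ \emph{regular} if:
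\begin{enumerate}
\item[(R1)] at most $\delta n$ mirrors in $Q_e$ are not lonely;
\item[(R2)] at most $\delta n$ middle lines have fewer than three mirrors of level $z$;
\item[(R3)] at most $20\zeta^2n$ mirrors of $e$ share a stretch with another mirror;
\item[(R4)] every cell of $e$ contains at least $\omega\eps p^2$ mirrors of kind 1;
\item[(R5)] any two cells of $e$ in the same row are linked by at least $\omega\eps^2p^3$ lines.
\end{enumerate}
Regularity depends only on the values of $\tau$ in $Q_e^+$.

\begin{lemma}\label{lem:regular}
There are $K=K(\theta)$ and a function $\eta=\eta(\theta,\eps)$, tending to $0$ with $\eps$, such that
\[
\PP^X(e\text{ is not regular}\mid\tau\text{ outside }Q_e^+)\leq\eta .
\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:loops}(a), the set of mirrors in $Q_e^+$ lies stochastically between Bernoulli sets of densities $\eps/2$ and $2\eps$. The mirrors of kind 1 dominate a Bernoulli set of density $(1-\theta)\eps/2$.

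The mean of the number in (R1) is at most $CK^2n^2\eps^2p=o(n)$, so Markov's inequality applies.

For (R2), there are $(2K+1)n$ middle lines, each with $(2K+1)n/2$ vertices of level $z$. At density $\eps/2$, each has fewer than three such mirrors with probability at most $Ce^{-K\zeta/4}$. Choose $K$ with $C(2K+1)e^{-K\zeta/4}<\delta/2$, and apply Chebyshev's inequality in each of the two layers.

The number in (R3) is at most $\sum Y(Y-1)$, where the sum is over the $n$ stretches through $e$ and $Y$ counts the mirrors on a stretch. At density $2\eps$ each term has mean at most $(4\eps n)^2$ and bounded variance. Chebyshev's inequality again applies in each layer.

A cell has $p^2/4$ vertices, so the number in (R4) dominates a binomial variable of mean at least $2\omega\eps p^2$. In (R5) there are $p/2$ disjoint lines. Given all the others, each links $h$ and $h'$ with probability at least
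\[
(p/2)^2\big((1-\theta)\eps/2\big)^2(1-2\eps)^n\geq4\omega\eps^2p^2 .
\]
The two means are of orders $\eps^{-3/5}$ and $\eps^{-2/5}$, and there are at most $(n/p)^4$ pairs of cells. Chernoff's bound finishes the proof.
\end{proof}

\subsection{Resampling the Lonely Mirrors}\label{sec:resample}
Fix a set $A\subset\Lambda$ for which the sets $Q_e^+$, $e\in A$, are disjoint. Call the lonely mirrors in $\bigcup_{e\in A}Q_e$ \emph{free}.

\subsubsection{Hubs and Tracks}
A \emph{hub} is the set of free mirrors of one kind in one cell. There are
\[
H=6(2K+1)^2(n/p)^2|A|
\]
hubs, some possibly empty. The two windows of a free mirror are its $x$-\emph{port} and its $y$-\emph{port}.

Condition on the positions, kinds and pairings of all mirrors that are not free, and on the sets of ports of every hub. What remains of $\tau$ is, for each hub, a bijection between its $x$-ports and its $y$-ports. Changing a bijection preserves the number of mirrors in every window. So all bijections are possible, and they give the same value of $\prod_v\pi_{\tau_v}$.

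A \emph{track} is a curve obtained by following the pairings at the mirrors that are not free and going straight everywhere else. The tracks, and the order of the ports on them, do not depend on the bijections. At most two tracks are open.

An arrow configuration gives a direction to each piece of a track between consecutive ports. The \emph{state} of a port is the pair of arrows at its ends, $(\sigma_W,\sigma_E)$ or $(\sigma_S,\sigma_N)$. The state is \emph{passing} if the two arrows are equal. The conditional weight of the bijections and arrows is the product of the factors $W_1$ or $W_2$ over the matched pairs of ports.

\subsubsection{Pruning}
Suppose that a closed track carries exactly one port. This port is necessarily passing. The sum of $W_1$, or of $W_2$, over its two passing states is the indicator that its partner is passing. We may therefore reveal the partner, sum over the direction of the track, and erase both ports. Repeat this, in a fixed order, until no closed track carries exactly one port.

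Let $\mathcal D$ denote everything revealed so far. Each step is determined by the previous ones, so all bijections between the surviving ports of a hub are compatible with $\mathcal D$.

\begin{lemma}\label{lem:prune}
Let $e\in A$ be regular. Then at most $11\delta n$ mirrors of $e$ are erased or not lonely. All but at most $36\delta n$ of the lines linking cells of $e$ have the following property: the two mirrors are free, and their $x$-ports survive and lie on a track with at least three surviving ports.
\end{lemma}
\begin{proof}
Let $z$ be the level of $e$. Cut the middle lines into \emph{segments} at the mirrors that are not lonely. Every mirror inside a segment is free, so each segment lies in one track. Form a graph whose vertices are the segments and whose edges are the lonely mirrors of level $z$ in $Q_e$. Its \emph{core} is the largest subgraph of minimum degree at least two.

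No edge of the core is erased. Indeed, when the first one is erased, each of its two ports still shares a segment with a port of another core edge. So neither port is alone on its track, which is a contradiction.

Let $d$ be the number of segments of degree one or two. A line with $i\geq1$ mirrors that are not lonely has at most $2i$ segments. Hence (R1) and (R2) give $d\leq5\delta n$.

The core is reached by deleting leaves one at a time. So the number of edges outside the core is at most the number of non-isolated vertices outside the core, and these vertices have average degree at most two. Among them, those of degree at least three are therefore no more numerous than the leaves. It follows that at most $2d$ edges lie outside the core. With (R1) this proves the first claim.

A segment of degree two in the core either has degree two or meets an edge outside the core, so there are at most $5d$ such segments. A linking line has the stated property unless one of its mirrors is not lonely, or is outside the core, or lies on such a segment. This excludes at most $\delta n+2d+5d\leq36\delta n$ lines.
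\end{proof}

\subsection{The Trace Bound}
Sort the states of the surviving ports into \emph{classes}. In a hub of kind 1 there are three: the state occurring at a sink, the state occurring at a source, and the two passing states. In a hub of kind 2 there are four: the class of an $x$-port is its state, and the class of a $y$-port is the unique state of an $x$-port compatible with it under $P_+$.

Matched ports must have the same class. So the class frequencies $\rho_h$ of a hub $h$ are the same for its $x$-ports and its $y$-ports. For kind 1 we write them as $(\rho_+,\rho_-,\rho_0)$, in the order above.

Call two surviving $x$-ports of kind 1 a \emph{good pair} if they lie on the same $x$-line with no mirror between them, and their track carries at least three surviving ports.

\begin{lemma}\label{lem:trace}
Fix frequencies $\rho=(\rho_h)$ and a family of disjoint good pairs. Then
\[
\PP^X(\text{the class frequencies equal }\rho\mid\mathcal D)\leq4(p+1)^{3H}\prod\|R(\rho_h)R(\rho_{h'})\| ,
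\]
where the product is over the family, and $h,h'$ are the hubs of the western and the eastern port of a pair.
\end{lemma}
\begin{proof}
Let $W_h(\sigma)$ be the weight of the surviving mirrors of $h$, averaged over the bijections. Tracks with no surviving ports contribute a constant factor, and we discard them. The conditional law of the arrows on the other tracks is proportional to $\prod_hW_h(\sigma)$. The normalizing sum is at least $1$, because it is an average, over bijections and pairings, of the number of consistent orientations. So it is enough to bound the sum of $\prod_hW_h(\sigma)$ over the $\sigma$ with frequencies $\rho$.

Give a port the factor $f=2^{-1/2}$ if it is passing and of kind 1, and $f=1$ otherwise. Suppose that $h$ has $N\leq p$ surviving mirrors, and that $N_i=N\rho_{h,i}$ of them are of class $i$. Then
\[
W_h(\sigma)=\frac{\prod_iN_i!}{N!}\prod_{\text{ports of }h}f\ \leq\ (p+1)^3\prod_{\text{ports of }h}f\sqrt{\rho_{h,\text{class}}}.
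\]
The inequality holds because the multinomial distribution with parameters $(N,\rho_h)$ has at most $(N+1)^3$ values, and $(N_i)$ is a most likely one.

As a function of the two arrows of a port, $f\sqrt{\rho_{h,\text{class}}}$ is a nonnegative $2\times2$ matrix of Frobenius norm $1$. For an $x$-port of kind 1 it is $R(\rho_h)$. Now sum the product of these factors over all $\sigma$, dropping the constraint on the frequencies. The sum factorizes over the tracks.

A closed track gives the trace of a product of the matrices of its ports, up to transpositions and permutations of rows and columns. Multiply the two matrices of each chosen pair into one. By the pruning and the definition of a good pair, at least two factors remain. So the trace is at most the product of their Frobenius norms. An open track gives at most twice the corresponding product.
\end{proof}

\subsection{Proof of Proposition \ref{prop:peierls}}
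First let $A$ be as in Section \ref{sec:resample}. We claim that, for small $\eps$,
\begin{equation}\label{eq:regbad}
\PP^X(\text{every }e\in A\text{ is regular and has }k_e\leq M)\leq4\exp\big(-\omega\zeta^2n|A|/200\big).
\end{equation}
Take a configuration in this event, with data $\mathcal D$ and frequencies $\rho$. Let $e\in A$ and $m=n/p$, so that $e$ has $m^2$ cells. By (R3), $e$ contains at most $M+20\zeta^2n\leq21\zeta^2n$ sinks.

Call a cell of $e$ \emph{poor} if its hub of kind 1 has at least $\omega\eps p^2/2$ surviving mirrors and has $\rho_+\leq\chi$. By (R4) and Lemma \ref{lem:prune}, the first condition fails for at most $22\delta n/(\omega\eps p^2)$ cells. Among the others, the second fails for at most $42\zeta^2n/(\chi\omega\eps p^2)$ cells. Since $n/(\eps p^2)=m^2/(\eps n)$ and $\eps n\to\zeta$, both numbers are at most $m^2/4$ by (\ref{eq:zeta}).

So at least $m^2/2$ cells are poor. By convexity, at least $m^3/10$ pairs of poor cells lie in a common row. By (R5) they are linked by at least $\omega\eps^2n^3/10\geq\omega\zeta^2n/11$ distinct lines. By Lemma \ref{lem:prune}, at least $\omega\zeta^2n/20$ of these lines give good pairs, and these pairs are disjoint.

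Thus Lemmas \ref{lem:trace} and \ref{lem:matrix} apply to every $(\mathcal D,\rho)$ that occurs on our event. Given $\mathcal D$ there are at most $(p+1)^{3H}$ possible $\rho$. The probability in (\ref{eq:regbad}) is therefore at most
\[
4(p+1)^{6H}\,0.9^{\,\omega\zeta^2n|A|/20}.
\]
The ratio $H/|A|$ is of order $\eps^{-2/5}$, while $n$ is of order $\eps^{-1}$. This proves (\ref{eq:regbad}).

An arbitrary nonempty $A\subset\Lambda$ has a subset $A'$ with disjoint sets $Q_e^+$ and $|A'|\geq|A|/(CK^2)$. Either at least half of the patches of $A'$ are not regular, or at least half are regular. By Lemma \ref{lem:regular} and (\ref{eq:regbad}), the probability in the proposition is at most
\[
2^{|A'|}\Big(\eta^{|A'|/2}+4e^{-\omega\zeta^2n|A'|/400}\Big).
\]
For small $\eps$ this is at most $q^{|A|}$. \qed

\section{Adding a Flux Line}

In this section $M\geq8$ is a large and $q$ a small absolute constant. We take $\eps$ so small that Proposition \ref{prop:peierls} holds with $M+4$ and $q$. Distances in $\ZZ^3$ are $\ell^\infty$ distances.

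\subsection{Routes}
For two finite sequences in $\ZZ^3$, define their \emph{overlap} by
\[
J=\sum_{t,t'}e^{-|u_t-u'_{t'}|}.
\]
The next lemma is proved in Appendix \ref{app:routes}.

\begin{lemma}\label{lem:routes}
Any two points of $\ZZ^3$ at distance $T\geq1$ can be joined by a random sequence $u_0,\dots,u_T$, with a translation covariant law, in such a way that the following hold. The steps have length at most $C$, and the sequence stays within $CT^{3/4}$ of the segment $[u_0,u_T]$. For an absolute constant $\lambda>0$ and any two independent such sequences, with arbitrary endpoints,
\[
\EE e^{\lambda J}\leq1+4\lambda\,\EE J\leq2 .
\]
\end{lemma}

Join each $\alpha(u_t)$ to $\alpha(u_{t+1})$ by a shortest path in $\HH$. The set $\gamma$ of the edges used is a \emph{route} of \emph{span} $T$. The overlap $J(\gamma,\gamma')$ of two routes, or of two unions of routes, is that of the underlying sequences. Routes are always sampled independently of $(F,k)$.

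\subsection{Detours}
Since $\HH$ is connected and periodic, its cycle space over $\ZZ/2\ZZ$ is generated by cycles of diameter at most some absolute constant $r$. A set of patches is \emph{$r$-connected} if it becomes connected when patches at distance at most $r$ are declared adjacent. We write $\mathcal N(B)$ for the set of patches within distance $r$ of $B$. We only use routes whose $2rT^{1/8}$-neighborhood lies in $\Lambda$.

Let $B(k)=\{e\in\Lambda:k_e\leq M\}$, and call its $r$-connected components \emph{clusters}. Let $B_\gamma(k)$ be the union of the clusters that meet $\gamma$. The route $\gamma$ is \emph{clear} if each of these clusters has at most $T^{1/8}$ elements and the endpoints of $\gamma$ are joined by a path in
\[
\big(\gamma\cup\mathcal N(B_\gamma)\big)\setminus B_\gamma .
\]
In that case the \emph{detour} of $\gamma$ is the first simple such path in some fixed order. It has at most $CT^{9/8}$ edges, and $k_e>M$ on each of them.

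Put $\Gamma_e=1$ if the detour crosses $e$ from an $x$-node to a $y$-node, $\Gamma_e=-1$ if it crosses in the opposite direction, and $\Gamma_e=0$ otherwise. Adding $\Gamma=\Gamma(k,\gamma)$ to $k$ raises the left side of (\ref{eq:deg}) by one at the initial node, lowers it by one at the final node, and preserves it elsewhere. The next lemma is proved in Appendix \ref{app:detours}.

\begin{lemma}\label{lem:clear}
If $q$ is small enough, there is an absolute constant $T_0\geq3$ such that every fixed route of span at least $T_0$ is clear with probability at least $0.9$.
\end{lemma}

\subsection{The Second Moment}
We consider two situations.

In the \emph{open case}, $\gamma$ is a route from $\alpha$ to $\beta$. Sample $(F,k)$ from $\mu$ on $\Omega_0$. Let $\nu$ be the law of $(F,k+\Gamma)$, restricted to the event that $F\in\mathcal A$ and $\gamma$ is clear. It is a sub-probability measure on $\Omega_+$. We put $\Theta=4n^3$.

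In the \emph{closed case}, $\gamma$ is the union of four independent routes forming a closed quadrilateral, translated by an independent random vector. We let $\Gamma$ be the sum of the four vectors defined above if all four routes are clear, and $\Gamma=0$ otherwise. The law $\nu$ of $(F,k+\Gamma)$ is a probability measure on $\Omega_0$. In this case we put $\Omega_\pm=\Omega_0$ and $\Theta=1$.

In both cases, Proposition \ref{prop:peierls} and Lemma \ref{lem:embed} give
\begin{equation}\label{eq:theta}
\mu\big(\Omega_-\cap\{k_e\leq M+4\text{ for all }e\in A\}\big)\leq\Theta q^{|A|}\qquad\text{for all }A\subset\Lambda .
\end{equation}
Also, in both cases $|\Gamma_e|\leq4$, the vector $\Gamma$ depends on $k$ only through $B_\gamma(k)$, and it is supported on edges of $\gamma\cup\mathcal N(B_\gamma(k))$ with $k_e>M$.

\begin{proposition}\label{prop:second}
Let $\gamma^1,\gamma^2$ be independent copies of $\gamma$. If $M$ is large enough and $q$ is small enough, then
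\[
\sum_{\Omega_+}\frac{\nu(F,k)^2}{\mu(F,k)}\leq\Theta\,\EE\exp\Big(\frac{\lambda}{16}J(\gamma^1,\gamma^2)\Big).
\]
\end{proposition}
\begin{proof}
Expand the square and fix $\gamma^1,\gamma^2$. We have to bound
\begin{equation}\label{eq:sum}
\sum\frac{\mu(F,k^1)\,\mu(F,k^2)}{\mu(F,k^1+\Gamma^1)},
\end{equation}
where $\Gamma^i=\Gamma(k^i,\gamma^i)$ and the sum is over $F,k^1,k^2$ with $k^1+\Gamma^1=k^2+\Gamma^2$. Put
\[
k^0=k^1-\Gamma^2=k^2-\Gamma^1 .
\]
If $\Gamma^2_e=0$ then $k^0_e=k_e^1\geq0$. Otherwise $k^0_e\geq k^2_e-4>M-4$. Hence $(F,k^0)\in\Omega_-$. By (\ref{eq:mu}), a term of (\ref{eq:sum}) equals
\begin{equation}\label{eq:ratio}
\mu(F,k^0)\prod_e\frac{(k^0_e+\Gamma_e^1+\Gamma_e^2)!\;k^0_e!}{(k^0_e+\Gamma^1_e)!\;(k^0_e+\Gamma^2_e)!}\ \leq\ \mu(F,k^0)\,(1+C/M)^{I},
\end{equation}
where $I$ is the number of edges on which both $\Gamma^1$ and $\Gamma^2$ are nonzero.

Now fix $k^0$. The set $\{e\in\Lambda:k_e^0\leq M+4\}$ contains $B(k^1)$ and $B(k^2)$. Call its $2r$-connected components \emph{islands}. An island is \emph{shared} if it is within distance $r$ of both $\gamma^1$ and $\gamma^2$. Let $D$ be the union of the shared islands. We make two observations.

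\emph{At most $4^{|D|}$ pairs $(k^1,k^2)$ give rise to $k^0$.} The vector $\Gamma^1$ is determined by the restriction of $B(k^1)$ to the islands that meet $\gamma^1$. Suppose that such an island contains an edge with $\Gamma_e^2\neq0$. Then $e\in\gamma^2$, or $e$ is within distance $r$ of a cluster of $B(k^2)$ that meets $\gamma^2$. In either case the island meets $\gamma^2$, so it is shared. Thus $k^1=k^0$ on the islands that meet $\gamma^1$ and are not shared. So $\Gamma^1$ is determined by $B(k^1)\cap D$, and likewise $\Gamma^2$ is determined by $B(k^2)\cap D$. Together with $k^0$, they determine $k^1$ and $k^2$.

\emph{We have $I\leq|\gamma^1\cap\gamma^2|+C|D|$.} Take an edge counted by $I$ that is not in $\gamma^1$, say. It is within distance $r$ of an island meeting $\gamma^1$. It also lies in $\gamma^2$ or within distance $r$ of an island meeting $\gamma^2$, and in the latter case the two islands coincide. So the edge belongs to $\mathcal N(D)$.

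By (\ref{eq:ratio}) and these observations, (\ref{eq:sum}) is at most
\[
(1+C/M)^{|\gamma^1\cap\gamma^2|}\sum_{(F,k^0)\in\Omega_-}\mu(F,k^0)\,C^{|D|}.
\]
Let $\mathcal U$ be the family of nonempty $2r$-connected sets within distance $r$ of both $\gamma^1$ and $\gamma^2$. The shared islands are disjoint members of $\mathcal U$. Summing over the possible collections and using (\ref{eq:theta}), we get
\[
\sum_{(F,k^0)\in\Omega_-}\mu(F,k^0)\,C^{|D|}\leq\Theta\prod_{U\in\mathcal U}\big(1+(Cq)^{|U|}\big)\leq\Theta\exp\sum_{U\in\mathcal U}(Cq)^{|U|}.
\]
At most $C^s$ such sets of size $s$ are within distance $r$ of a given $e\in\gamma^1$. If one of them is also within distance $r$ of $e'\in\gamma^2$, then $\operatorname{dist}(e,e')\leq2rs$. So for small $q$,
\[
\sum_{U\in\mathcal U}(Cq)^{|U|}\leq Cq\sum_{e\in\gamma^1,\ e'\in\gamma^2}\exp\big(-\operatorname{dist}(e,e')\big)\leq Cq\,J(\gamma^1,\gamma^2).
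\]
Also $|\gamma^1\cap\gamma^2|\leq CJ(\gamma^1,\gamma^2)$. Thus (\ref{eq:sum}) is at most $\Theta\exp\big(C(M^{-1}+q)J\big)$. It remains to choose $M$ and $q$ with $C(M^{-1}+q)\leq\lambda/16$.
\end{proof}

\section{Deconfinement and the Pinch Point}

We now prove Theorem \ref{thm:main}. The constants $M$ and $q$ have been chosen, and they determine $\eps_0(\theta)$. In this section the weights are fixed. The constants $\kappa_i>0$ and those implicit in $O(\cdot)$ may depend on the weights, and hence on $n$, but not on $L$.

\subsection{Deconfinement}
After a lattice translation we may assume that $u$ and $v$ lie in $[-L/4-4,L/4+4]^3$. Let $\alpha$ and $\beta$ be the nodes of the form $\alpha(\cdot)$ nearest to them. If the span between these nodes is less than $T_0$, then $u$ and $v$ are at distance $O(1)$. In that case (i) follows from Lemma \ref{lem:loops}(b,c), starting from $\PP(g\lra g)=1$.

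Otherwise we use the open case. The route and its detours stay within $O(L^{3/4})$ of the segment $[u,v]$, so they lie in $\Lambda$. By Lemma \ref{lem:clear} and (\ref{eq:A}), the mass of $\nu$ is at least $\frac12$. The Cauchy--Schwarz inequality, Proposition \ref{prop:second} and Lemma \ref{lem:routes} give
\[
\frac14\leq\mu(\Omega_+)\sum_{\Omega_+}\frac{\nu^2}{\mu}\leq8n^3\mu(\Omega_+).
\]
By Lemma \ref{lem:embed}, there are bonds $g,g'$ within distance $O(1)$ of $u,v$ with
\[
\PP(g\lra g')\geq\frac1{32n^6}.
\]
Apply Lemma \ref{lem:loops}(c) $O(1)$ times to move these bonds to $u$ and $v$. Then Lemma \ref{lem:loops}(b) gives (i).

\begin{remark}
The argument shows that $\PP(g\lra g')$ is bounded below uniformly in $g$, $g'$ and $L$. So the loop through a given bond contains, on average, a positive fraction of all the bonds.
\end{remark}

\subsection{The Pinch Point}
Let $\xi$ be as in (ii). We assume $|\xi_1|\geq|\xi_2|$, so that $|\xi_1|\geq|\xi|/2$. In the other case one exchanges the roles of $x$ and $y$ in the choice of the square below.

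Represent each node by its center in $\mathbb R^3$, and consider the nodes $\alpha(u)$ in $[-L/4,L/4]^3$. By averaging over $\phi$, we can choose a phase $\phi$ such that $\sin(\xi\cdot\alpha(u)+\phi)\geq\frac12$ for at least a third of them. Let $\mathcal P$ be the set of these $u$, so that $|\mathcal P|\geq\kappa_1L^3$. Put
\[
f(v)=\cos(\xi\cdot v+\phi),\qquad \Phi(F,k)=\EE\Big[\sum_vj(v)f(v)\ \Big|\ F,k\Big].
\]
Then $\operatorname{Var}_\mu\Phi\leq|V_L|\,S_L(\xi)$.

The contribution of the vertices that are not dimers is determined by $F$. A dimer in $e$ has $j=s_e$, where $s_e=1$ if the $x$-node of $e$ is below its $y$-node and $s_e=-1$ otherwise. By Proposition \ref{prop:dimer}, given $F$ and $k$, all crossings of active stretches in $e$ are equally likely to be dimers. Therefore
\begin{equation}\label{eq:Phi}
\Phi(F,k)=\Phi_0(F)+\sum_es_ek_ef_e(F),
\end{equation}
where $f_e(F)$ is an average of values of $f$ on the patch $e$.

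For small $|\xi|$, choose a multiple $\ell$ of $4n$ with $\frac1{40}\leq\ell|\xi|\leq\frac1{20}$. Note that $\ell\leq L/100$. Let $u$ be uniform in $\mathcal P$. Consider the square of side $\ell$, parallel to the $(x,z)$ plane, whose corners are the nodes with indices
\[
u,\qquad u+\big(\tfrac{\ell}{2n},0,0\big),\qquad u+\big(\tfrac\ell{2n},0,\tfrac\ell4\big),\qquad u+\big(0,0,\tfrac\ell4\big).
\]
We use the closed case, with four routes joining consecutive corners. They lie in $\Lambda$, and their spans exceed $T_0$ when $|\xi|$ is small.

On the square $\sin(\xi\cdot v+\phi)\geq0.4$. By Stokes' theorem, the integral $\oint f\,dz$ around the square has a sign independent of $u$, and its absolute value is at least $|\xi|\ell^2/5$.

Suppose that the four routes are clear, and draw their detours as polygonal lines through the centers of the nodes. Each step changes $z$ by $\pm1$, and its contribution to $s_e\Gamma_e$ is exactly this change. So by (\ref{eq:Phi}),
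\[
\Phi(F,k+\Gamma)-\Phi(F,k)=\oint_{\text{detours}}f\,dz+O(|\xi|\ell^{9/8}).
\]
Each detour has length $O(\ell^{9/8})$ and stays within $O(\ell^{3/4})$ of its side of the square. Projecting it onto that side sweeps out an area $O(\ell^{15/8})$. Hence the last integral differs from the integral around the square by $O(|\xi|\ell^{15/8})$.

For small $|\xi|$, the increment of $\Phi$ thus has a fixed sign and is at least $|\xi|\ell^2/10\geq\ell/400$ in absolute value. By Lemma \ref{lem:clear} the four routes are clear with probability at least $0.6$, and otherwise the increment is zero. We conclude that
\[
|\EE_\nu\Phi-\EE_\mu\Phi|\geq\ell/1000 .
\]

The overlap of two quadrilaterals is a sum of $16$ overlaps of routes. By Proposition \ref{prop:second}, convexity of the exponential and Lemma \ref{lem:routes},
\[
\sum_{\Omega_0}\frac{\nu^2}\mu-1\leq\frac\lambda4\,\EE J(\gamma^1,\gamma^2)=O\Big(\frac{\ell^2}{L^3}\Big).
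\]
The last estimate holds because $J$ has $O(\ell^2)$ terms, and averaging over $u$ gives each of them a mean of at most $C/|\mathcal P|$. Finally, the Cauchy--Schwarz inequality gives
\[
(\EE_\nu\Phi-\EE_\mu\Phi)^2\leq\operatorname{Var}_\mu\Phi\cdot\Big(\sum_{\Omega_0}\frac{\nu^2}\mu-1\Big).
\]
Hence $\operatorname{Var}_\mu\Phi\geq\kappa_2L^3$. Since $|V_L|=L^3/4$, this proves (ii). \qed

\appendix

\section{Construction of the Routes}\label{app:routes}

We prove Lemma \ref{lem:routes}. Suppose that $T=|u_0-u_T|$ is attained in the first coordinate; the other cases are the same. Let $\varphi(t)=\max(1-|t|,0)$, and let the vectors $U_{l,i}$ be independent and uniform in $\{0\}\times[-1,1]^2$. Put
\[
\psi(t)=\sum_{l\geq0}\sum_i2^{3l/4}\,U_{l,i}\;\varphi(2^{-l}t-i),
\]
where the inner sum is over the integers $i$ with $[(i-1)2^l,(i+1)2^l]\subset[0,T]$. Then $\psi(0)=\psi(T)=0$ and $|\psi|\leq CT^{3/4}$, and $\psi$ is $C$-Lipschitz. Let $u_t$ be the coordinatewise integer part of $u_0+\frac tT(u_T-u_0)+\psi(t)$. Its first coordinate moves monotonically, by one at each step.

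Let $\mathcal G_t$ be generated by the $U_{l,i}$ with $(i-1)2^l<t$. Then $u_t$ is $\mathcal G_t$-measurable. Let $s\geq t$ and $d=\min(s-t,T-s)\geq2$. Choose $l$ with $d/4<2^l\leq d/2$, and let $i$ be an integer nearest to $2^{-l}s$. Then $U_{l,i}$ occurs in the sum, is independent of $\mathcal G_t$, and enters $\psi(s)$ with a coefficient at least $\frac122^{3l/4}$. Therefore
\[
\PP(u_s=w\mid\mathcal G_t)\leq C(1+d)^{-3/2},
\]
and this bound is trivial for $d<2$. A given $w$ can be visited at only one time $s$, and the steps are bounded. So
\[
\sum_{s\geq t}\PP(u_s=w\mid\mathcal G_t)\leq C(1+|w-u_t|)^{-3/2}+C(1+|w-u_T|)^{-3/2}.
\]

Fix the second sequence $(u'_{t'})$, and put $J_s=\sum_{t'}e^{-|u_s-u'_{t'}|}$. One coordinate of $u'_{t'}$ is strictly monotone. Hence $J_s\leq C$, and the last display gives
\[
\EE\Big[\sum_{s\geq t}J_s\ \Big|\ \mathcal G_t\Big]\leq C .
\]
We finish with Khas'minskii's argument. Start from the identity
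\[
e^{\lambda\sum_{s\geq t}J_s}=1+\sum_{s\geq t}\big(e^{\lambda J_s}-1\big)\,e^{\lambda\sum_{s'>s}J_{s'}} .
\]
For small $\lambda$ we have $e^{\lambda J_s}-1\leq2\lambda J_s$. Downward induction on $t$ then gives
\[
\EE\big[e^{\lambda\sum_{s\geq t}J_s}\mid\mathcal G_t\big]\leq1+4\lambda\,\EE\Big[\sum_{s\geq t}J_s\ \Big|\ \mathcal G_t\Big]\leq2 .
\]
Take $t=0$ and average over the second sequence. \qed

\section{Existence of Detours}\label{app:detours}

We prove Lemma \ref{lem:clear}. Let $\alpha,\beta$ be the endpoints of $\gamma$. At most $C^s$ $r$-connected sets of size $s$ contain a given patch. By Proposition \ref{prop:peierls}, the probability that $\gamma$ meets a cluster with more than $T^{1/8}$ elements is at most $CT(Cq)^{T^{1/8}}$. This is less than $0.05$ for small $q$ and $T\geq T_0$.

Next suppose that $B_\gamma$ separates $\alpha$ from $\beta$ in the infinite graph $\HH$. Then it contains a minimal separating set $\Pi$. We use the following lemma of Tim\'ar \cite[Lemma 1]{Ti}: if a family of cycles generates the cycle space of a graph, then for every partition of a minimal edge cut between two vertices into two nonempty parts, some cycle of the family meets both parts. It shows that $\Pi$ is $r$-connected.

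One of $\alpha,\beta$ lies in a finite component of $\HH\setminus\Pi$. A fixed periodic, doubly infinite walk through this node meets $\Pi$ on both sides of it. Hence $\Pi$ is within distance $C|\Pi|$ of the node. By Proposition \ref{prop:peierls}, separation has probability at most $\sum_{s\geq1}Cs^3(Cq)^s$, which is less than $0.05$ for small $q$.

Finally, suppose that some path $\gamma'$ from $\alpha$ to $\beta$ avoids $B_\gamma$. Let $\gamma_0\subset\gamma$ be a path with the same endpoints. Working modulo $2$, write $\gamma_0+\gamma'=O_1+O_2$, where $O_1$ is a sum of generating cycles that meet $B_\gamma$ and $O_2$ is a sum of generating cycles that do not. The edge set
\[
\gamma_0+O_1=\gamma'+O_2
\]
has odd degree exactly at $\alpha$ and $\beta$, so it contains a path between them. The left side lies in $\gamma\cup\mathcal N(B_\gamma)$, and the right side avoids $B_\gamma$. So $\gamma$ is clear outside the two exceptional events above. \qed

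\end{document}
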